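# Brascamp–Lieb feasibility is equivalent to polynomial identity testing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of deciding whether a Brascamp–Lieb constant is finite when the exponents are given in binary. The problem is polynomial-time equivalent to testing whether an arithmetic circuit is nonzero. The same holds for semistability of quiver representations and for triangular operator scaling with specified marginals. In particular these problems are in RP, and so is exact membership in the moment polytope of operator scaling. Earlier general algorithms took time exponential in the bit length of the weights. The main tool is a minimum-cut algorithm for subspaces, which works over every field and uses polynomially many field operations regardless of the weights.

## 1. Introduction

### 1.1 The problems

All input numbers are rational and written in binary. Kraus operators may have Gaussian rational entries.

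**BL.** Given surjections $B_j:\mathbb R^k\to\mathbb R^{k_j}$ and exponents $p_j\ge0$, decide whether the Brascamp–Lieb inequality $\int\prod_j (f_j\circ B_j)^{p_j}\le C\prod_j(\int f_j)^{p_j}$ holds for all $f_j\ge 0$ with some finite $C$. By [BCCT], this happens if and only if

$$\sum_j p_jk_j=k\quad\text{and}\quad \dim W\le\sum_j p_j\dim B_jW\ \text{ for all subspaces }W\subseteq\mathbb R^k.\tag{1}$$

The vectors $p$ satisfying (1) form the *Brascamp–Lieb polytope*.

**QUIVER.** The input is a quiver representation $U$, with spaces $U_v$ and maps $A_a$, and integer weights $\theta_v$. Put $\theta(W)=\sum_v\theta_v\dim W_v$. Decide whether $U$ is *$\theta$-semistable* [Ki], meaning that $\theta(U)=0$ and $\theta(W)\le0$ for every subrepresentation $W$ over the algebraic closure. The real vectors $\theta$ with this property form the *King cone* of $U$.

**SCALE and TRI** [Fr]. The input consists of Kraus operators $A_a:\mathbb C^k\to\mathbb C^l$ and matrices $P=\operatorname{diag}(p)$, $Q=\operatorname{diag}(q)$, with $p,q$ nonincreasing and nonnegative. A pair $(g,h)$ of invertible matrices is an *$\varepsilon$-scaling* if the matrices $\tilde A_a=gA_ah$ satisfy

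$$\Big\|\sum_a\tilde A_a\tilde A_a^\dagger-Q\Big\|_F\le\varepsilon,\qquad \Big\|\sum_a\tilde A_a^\dagger\tilde A_a-P\Big\|_F\le\varepsilon .$$

SCALE asks whether $\varepsilon$-scalings exist for every $\varepsilon>0$. The pairs $(p,q)$ of unit sum for which they do form the *moment polytope*. TRI asks the same question with $g$ lower triangular and $h$ upper triangular.

**NZ.** Given a division-free arithmetic circuit over $\mathbb Z$, with no bound on the degree, decide whether it computes a nonzero polynomial. This is the complement of polynomial identity testing. It is in RP [IM]. If it is in P, then either $\mathrm{NEXP}\not\subseteq\mathrm{P/poly}$ or the permanent has no polynomial-size arithmetic circuits [KI].

### 1.2 Previous results

Uniform marginals give the noncommutative rank problem, which is in P [GGOW16, IQS]. For general weights, the known algorithms are pseudo-polynomial.

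- Garg, Gurvits, Oliveira and Wigderson [GGOW18] solve BL in time polynomial in the input length and the *common denominator* of the exponents.
- Franks [Fr] characterizes TRI and SCALE and finds scalings in time polynomial in $1/\varepsilon$; see also [BFG18, BFG19]. Exact decision requires exponentially small $\varepsilon$. He asks for running time polynomial in $\log(1/\varepsilon)$ and records the conjecture that the decision problem is in P.
- Iwamasa, Oki and Soma [IOS] solve QUIVER for acyclic quivers in time polynomial in the input length and $\max_v|\theta_v|$.

Polynomial algorithms for binary weights were known in special cases: BL with maps of rank one [Ba] or two [FSG, HIOS], and QUIVER with maps of rank one [IOS]. The results of [BCMW, VW] concern the moment polytope of a whole representation space rather than that of a given point.

In August 2026, Hirai [Hi] gave an approximation scheme for BL in the unit-cost model. He noted that it was unknown whether BL is NP-hard or solvable in polynomial time. For the null cone of $\prod_v\mathrm{SL}(U_v)$ acting on quiver representations, Maar [Ma] recently obtained polynomial time for types $A$ and $\hat A$, and for trees with uniform dimension vectors.

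### 1.3 New results

Let $K$ be any field and $V=K^n$ with $n\ge2$. Let $s$ be the first basis vector and $t$ the last coordinate functional. A **cut** is a subspace $W$ with $s\in W\subseteq\ker t$.

A **network** of size $d$ is an endomorphism $N$ of $K^d\otimes V$, that is, a $d\times d$ matrix with blocks $N_{ij}\in\operatorname{End}V$. Its **capacity** on a cut is

$$c_N(W)=\operatorname{rank}\big(K^d\otimes W\xrightarrow{\ N\ }K^d\otimes (V/W)\big).$$

**Theorem 1.** Let $N_1,\dots,N_m$ be networks of total size $D$, and let $w_1,\dots,w_m$ be nonnegative integers. A deterministic algorithm finds a cut minimizing
$$F=\sum_j w_jc_{N_j}.$$
It uses $\operatorname{poly}(n,D)$ arithmetic operations and zero tests in $K$. Its other work is polynomial in $n$, $D$ and the bit length of $w$. The cut it finds is also optimal among cuts over every extension field of $K$.

**Theorem 2.**

(a) BL, QUIVER and TRI are each equivalent to NZ under deterministic polynomial-time many-one reductions, and SCALE reduces to NZ. Hence all four problems are in RP. Hardness of QUIVER holds already for acyclic quivers with $\dim U_v\le3$ and matrix entries $0,\pm1$.

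(b) Exact separation and linear optimization over Brascamp–Lieb polytopes, King cones and the moment polytopes above can be done in polynomial time with an NZ oracle, and hence in randomized polynomial time.

(c) Over an explicitly given finite field, QUIVER is in P, and a subrepresentation maximizing $\theta$ can be found in polynomial time.

Thus none of these decision problems is NP-hard unless NP = RP. The conjecture that TRI is in P is equivalent to derandomizing polynomial identity testing.

**Theorem 3.** Null cone membership for $\prod_v\mathrm{SL}(U_v)$ acting on representations of acyclic quivers is polynomial-time Turing equivalent to NZ.

So a deterministic polynomial-time algorithm for the general null cone problem of [BFG19] would imply circuit lower bounds.

**Theorem 4.** For every $\nu\ge1$ there are instances of size $\operatorname{poly}(\nu)$ with the following properties.

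(a) A BL instance in which exactly one subspace violates (1). This subspace is rational, and every rational basis of it needs at least $2^{\nu-1}$ bits.

(b) A yes-instance of TRI, together with $\varepsilon=2^{-O(\nu)}$, for which every triangular $\varepsilon$-scaling has $\|g\|\,\|h\|\ge 2^{2^{\nu-1}-O(\nu)}$.

Part (b) answers Franks's $\log(1/\varepsilon)$ question in the negative, unconditionally, for triangular scalings written in binary.

### 1.4 Method

The usual reduction to uniform marginals makes $w_j$ copies of the $j$-th object. We instead process the weights one bit at a time, as in the scaling method for network flows [EK]. Each bit doubles the residual network, so we must repeatedly shrink it. Two lemmas make this possible, and in both the bound is independent of the size of the network:

1. If every cut has capacity greater than $n^6$, one unit of flow can be pushed.
2. Capacities up to $r$ can be recorded exactly by a network of size $2rn^6$.

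Several ingredients have precedents. Rank-valued cut capacities appear in [ADT]. The path search is related to the Wong sequences of [IQS], and the compression is modelled on sparse connectivity certificates [NI]. The hardness proof encodes arithmetic by subspaces, in the tradition of von Staudt.

## 2. Networks

In Sections 2 and 3, statements about all cuts include cuts over extension fields of $K$. We identify a scalar matrix $L$ with $L\otimes I_V$. For $x,y\in K^d$, write
$$N[x,y]=\sum_{i,j}x_iy_jN_{ij}\in\operatorname{End}V.$$

Clearly $0\le c_N\le nd$, $c_{N\oplus N'}=c_N+c_{N'}$, and $c_{\gamma N}=c_N$ for scalars $\gamma\neq0$. For scalar matrices $L\in K^{d'\times d}$ and $R\in K^{d\times d'}$, we call $LNR$ a **restriction** of $N$. It satisfies $c_{LNR}\le c_N$.

**Lemma 5.**

(a) *Feedback.* If $H\in K^{d\times d}$ and $I-HN$ is invertible, then $\tilde N=N(I-HN)^{-1}$ satisfies $c_{\tilde N}=c_N$.

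(b) *Pivot at $(x,y)$.* Put $\sigma=y\otimes s$ and $\varphi=x^{\mathsf T}\otimes t$. Suppose that $\gamma=\varphi N\sigma=t(N[x,y]s)$ is nonzero. Then $N'=N-\gamma^{-1}N\sigma\varphi N$ satisfies $c_{N'}=c_N-1$.

*Proof.* Fix a cut $W$ and put $\mathbf W=K^d\otimes W$.

(a) We have $c_N(W)=\dim\mathbf W-\dim\{u\in\mathbf W:Nu\in\mathbf W\}$. The bijection $u\mapsto u'=u-HNu$ satisfies $\tilde Nu'=Nu$. The map $H$ preserves $\mathbf W$. So when $Nu\in\mathbf W$, we have $u\in\mathbf W$ if and only if $u'\in\mathbf W$. The two kernels therefore have equal dimension.

(b) Let $\bar N$ be the induced map from $\mathbf W$ to $(K^d\otimes V)/\mathbf W$. Since $\sigma\in\mathbf W$ and $\varphi(\mathbf W)=0$, the map induced by $N'$ is
$$u\mapsto\bar N\big(u-\gamma^{-1}\varphi(\bar Nu)\,\sigma\big).$$
Its kernel is spanned by $\ker\bar N$ and $\sigma$. Finally, $\sigma\notin\ker\bar N$ because $\gamma\ne0$. ∎

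The next two proofs use a common operation. We maintain subspaces $X,Y\subseteq K^d$, both initially $K^d$, and put
$$\mathcal E(X,Y)=\operatorname{span}\{N[x,y]:x\in X,\ y\in Y\}\subseteq\operatorname{End}V.$$
To **extract** a pair $(x,y)\in X\times Y$ means to update
$$X\leftarrow\{x'\in X:N[x',y]=0\},\qquad Y\leftarrow\{y'\in Y:N[x,y']=0\}.$$
An extraction lowers each of $\dim X$ and $\dim Y$ by at most $n^2$. Successively extracted pairs $(x_i,y_i)$ satisfy
$$N[x_i,y_j]=0\qquad(i\ne j).\tag{2}$$

Put $\Delta=n^6$.

**Lemma 6 (augmentation).** Given a network $N$ of size $d$, one can find in $\operatorname{poly}(n,d)$ field operations either

- a cut $W$ with $c_N(W)\le\Delta$, or
- $H,x,y$ such that $I-HN$ is invertible and $N(I-HN)^{-1}$ admits a pivot at $(x,y)$.

In the second case, Lemma 5 gives a network of size $d$ with capacity function $c_N-1$.

*Proof.* We work in phases, carrying $X$ and $Y$ over from one phase to the next.

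At the start of a phase let $\mathcal E=\mathcal E(X,Y)$. Let $\mathcal E^j$ be the span of all products of $j$ elements of $\mathcal E$, with $\mathcal E^0=KI$. Compute
$$W=\sum_{j=0}^{n-1}\mathcal E^js,$$
the smallest $\mathcal E$-invariant subspace containing $s$. If $t(W)=0$, output the cut $W$.

Otherwise choose $\ell$ with $1\le\ell<n$ and $t\,\mathcal E^\ell s\ne0$. For $i=1,\dots,\ell$, do the following.

1. If the current space $\mathcal E(X,Y)$ is smaller than $\mathcal E$, abandon the phase and start a new one.
2. Otherwise choose basis vectors $x_i$ of $X$ and $y_i$ of $Y$ such that $a_i=N[x_i,y_i]$ satisfies $t\,\mathcal E^{\ell-i}a_i\cdots a_1s\ne0$. Extract $(x_i,y_i)$.

The choice in step 2 is possible because $t\,\mathcal E^{\ell-i+1}a_{i-1}\cdots a_1s\neq0$ and the values of $N[\cdot,\cdot]$ on pairs of basis vectors span $\mathcal E$.

Each abandoned phase lowers $\dim\mathcal E$, so at most $n^2$ phases are abandoned. Each makes fewer than $n$ extractions. All steps are linear algebra in dimension $\operatorname{poly}(n,d)$.

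*Suppose a cut $W$ is output.* Then $X$ and $Y$ have codimension at most $n^5$. Since $\mathcal E(X,Y)$ preserves $W$, the map defining $c_N(W)$ sends $Y\otimes W$ into $X^\perp\otimes(V/W)$, where $X^\perp$ is the annihilator of $X$. Hence
$$c_N(W)\le n^5\dim W+n^5\dim(V/W)=\Delta.$$

*Suppose a phase is completed.* Let $L$ have rows $x_1^{\mathsf T},\dots,x_\ell^{\mathsf T}$ and let $R$ have columns $y_1,\dots,y_\ell$. By (2),
$$LNR=A:=\operatorname{diag}(a_1,\dots,a_\ell).$$
Let $S$ be the $\ell\times\ell$ matrix with ones in positions $(i+1,i)$ and zeros elsewhere. Put $H=RSL$.

For $j\geq1$ we have $(HN)^j=R(SA)^{j-1}SLN$. Since $SA$ is nilpotent, so is $HN$. Therefore $\tilde N=N(I-HN)^{-1}$ exists, and
$$L\tilde NR=\sum_{j\ge0}A(SA)^j.$$
The $(\ell,1)$ block of this matrix is $\tilde N[x_\ell,y_1]=a_\ell\cdots a_1$. Since $t(a_\ell\cdots a_1s)\ne0$, we can pivot at $(x_\ell,y_1)$. ∎

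For functions on cuts, write $f\equiv_r f'$ if $\min(f,r)=\min(f',r)$ on every cut.

**Lemma 7 (compression).** Given a network $N$ of size $d$ and an integer $r\ge1$, one can find in $\operatorname{poly}(n,d,r)$ field operations a restriction $N'$ of size $2rn^6$ with $c_{N'}\equiv_r c_N$.

*Proof.* Perform $r$ rounds of extractions. In each round, repeatedly extract a pair whose value $N[x,y]$ lies outside the span of the values already extracted *in that round*. End the round when no such pair remains. It suffices to examine pairs of basis vectors.

A round has at most $n^2$ extractions, so the final spaces $X,Y$ have codimension at most $rn^4$. Also, for every round, the span of its values contains the final space $\mathcal E(X,Y)$.

Choose complements $X^c,Y^c$ of $X,Y$ in $K^d$, and put
$$X_0=\{x\in X:N[x,Y^c]=0\},\qquad Y_0=\{y\in Y:N[X^c,y]=0\}.$$
These have codimension at most $rn^4(1+n^2)$ in $K^d$.

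Let $X'$ be spanned by a complement of $X_0$ in $K^d$ together with all extracted vectors $x_i$. Define $Y'$ in the same way. Both have dimension at most $r(n^6+n^4+n^2)\le2rn^6$. Let $N'=LNR$, where the rows of $L$ span $X'$ and the columns of $R$ span $Y'$, padded with zeros to the stated size. Then $c_{N'}\le c_N$.

Fix a cut $W$.

*Case 1: some element of $\mathcal E(X,Y)$ does not preserve $W$.* Then each round extracted a value that does not preserve $W$. By (2), the block diagonal matrix of these $r$ values is a restriction of $N'$. Hence $r\le c_{N'}(W)\le c_N(W)$.

*Case 2: $\mathcal E(X,Y)$ preserves $W$.* Then $N[x,y]$ preserves $W$ whenever $x\in X_0$ or $y\in Y_0$. Choose $x_i'\in X'$ and $y_i'\in Y'$ congruent to the $i$-th standard basis vector modulo $X_0$ and $Y_0$, respectively. Each difference $N_{ij}-N[x_i',y_j']$ preserves $W$. So the network with blocks $N[x'_i,y'_j]$ has capacity $c_N(W)$ on $W$. This network is a restriction of $N'$, and therefore $c_{N'}(W)=c_N(W)$. ∎

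## 3. Capacity scaling

Put $\Gamma=nD$, so that $\sum_jc_{N_j}\le\Gamma$. When all weights are less than $2^b$, define
$$F_i=\sum_j\lfloor 2^{i-b}w_j\rfloor\,c_{N_j}\qquad(0\le i\le b).$$
Then $F_0=0$ and $F_b=F$. Moreover,
$$F_{i+1}=2F_i+c_{G_i},$$
where $G_i$ is the direct sum of those $N_j$ whose weight has next binary digit 1.

We will use the following observation. If $c_M\equiv_rF_i-v$ and $0\le\rho\le r$, then
$$c_{M\oplus M\oplus G_i}-\rho\ \equiv_r\ F_{i+1}-2v-\rho.\tag{3}$$
Indeed, on a given cut, $c_M$ and $F_i-v$ are either equal or both at least $r$. In the first case the two sides of (3) are equal. In the second case both are at least $2r-\rho\ge r$.

### Proof of Theorem 1

We first shorten the weights. The algorithm of Frank and Tardos [FT] computes, in polynomial time, an integer vector $w'$ of bit length $\operatorname{poly}(m,\log\Gamma)$ such that $\operatorname{sign}(w'\cdot z)=\operatorname{sign}(w\cdot z)$ for all integer vectors $z$ with $\|z\|_1\le\Gamma$. Thus $w'\ge0$, and $w'$ has the same minimizing cuts as $w$. Replace $w$ by $(\Delta+1)w'$. Now we can take $b=\operatorname{poly}(n,D)$, and all values of $F$ are multiples of $\Delta+1$.

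Let $r=2\Delta+\Gamma$. For $i=0,\dots,b$ we construct an integer $v_i$, a network $M_i$ of size $2rn^6$, and a cut $W_i$ over $K$, such that
$$c_{M_i}\equiv_rF_i-v_i,\qquad F_i(W_i)-v_i\le\Delta.$$
Start with $v_0=0$, $M_0=0$ and $W_0=Ks$.

Given stage $i$, form $M=M_i\oplus M_i\oplus G_i$. Since $\Delta<r$, we have $c_{M_i}(W_i)\le\Delta$, and so $c_M(W_i)\le r$.

Apply Lemma 6 repeatedly, replacing the network after each augmentation, until the lemma returns a cut $W_{i+1}$. Each augmentation lowers all capacities by one, and capacities are nonnegative. So the number $\rho$ of augmentations is at most $r$.

Put $v_{i+1}=2v_i+\rho$. By (3), the final network $M'$ satisfies $c_{M'}\equiv_rF_{i+1}-v_{i+1}$. Since $c_{M'}(W_{i+1})\le\Delta<r$, we get $F_{i+1}(W_{i+1})-v_{i+1}\le\Delta$. Compress $M'$ by Lemma 7 to obtain $M_{i+1}$.

At the end, $F\ge v_b$ on every cut over every extension field, while $F(W_b)\le v_b+\Delta$. The values of $F$ are multiples of $\Delta+1$, so $W_b$ is optimal.

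There are $b$ stages. Each makes at most $r+1$ calls to Lemma 6 and one call to Lemma 7, on networks of size at most $4rn^6+D$. ∎

### A version without branching

Over $\mathbb Q$, the numbers in this algorithm can become exponentially long. To handle this, we express the decision problem as a single circuit.

**Proposition 8.** Given $n$ and the network sizes in unary, and the weights $w$ and an integer $\tau\ge0$ in binary, one can construct in polynomial time a division-free circuit for an integer polynomial $\Phi(N_1,\dots,N_m;\xi)$ with the following property. For every field $K$ and all networks of the given sizes over $K$,
$$\min F\ge\tau\iff\Phi(N_1,\dots,N_m;\xi)\ne0\ \text{ in }K[\xi].$$

*Proof.* By Theorem 1, $\min F$ does not change under field extension.

Put $\kappa=\Gamma+\Delta$ and $r=\kappa+1$. Multiply $w$ and $\tau$ by $r$, and choose $b$ so that all these numbers are less than $2^b$. Define
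$$\tau_i=\lfloor2^{i-b}\tau\rfloor,\qquad v_i=\max(0,\tau_i-\kappa),\qquad\rho_i=v_{i+1}-2v_i.$$
If $\tau_i\ge\kappa$, then $\rho_i\in\{\kappa,\kappa+1\}$. Otherwise $0\le\rho_i<\kappa$. In both cases $0\le\rho_i\le r$. Also $v_0=0$.

The circuit starts from $M_0=0$. At stage $i=0,\dots,b-1$ it forms $M=M_i\oplus M_i\oplus G_i$. It then repeats the following step $\rho_i$ times, each time with fresh variables as the entries of $H,x,y$:
$$\delta=\det(I-HM),\quad \tilde M=M\operatorname{adj}(I-HM),\quad\gamma=\varphi\tilde M\sigma,\quad M\leftarrow\gamma\tilde M-\tilde M\sigma\varphi\tilde M.$$
Here $\sigma=y\otimes s$ and $\varphi=x^{\mathsf T}\otimes t$. The stage ends by setting $M_{i+1}=LMR$, of size $2rn^6$, with fresh variables as the entries of $L$ and $R$.

Let $\xi$ list all the fresh variables, and let $\Phi$ be the product of all the factors $\delta\gamma$. Determinants and adjugates have polynomial-size division-free circuits [Be], so the construction takes polynomial time.

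*Suppose $\Phi\ne0$.* Choose a value of $\xi$ over the algebraic closure at which $\Phi$ does not vanish. By Lemma 5, each step lowers every capacity by exactly one. Restriction does not increase capacities. So by induction, $0\le c_{M_i}\le F_i-v_i$. Hence $F\ge v_b\ge\tau-\kappa$. Both $\tau$ and the values of $F$ are multiples of $\kappa+1$, so $F\ge\tau$.

*Suppose $F\ge\tau$.* Then $F_i\ge2^{i-b}F-\Gamma\ge\tau_i-\Gamma$. We choose values for the variables in order, maintaining $c_{M_i}\equiv_rF_i-v_i$.

If $\rho_i>0$, then $v_{i+1}=\tau_{i+1}-\kappa$, and so $F_{i+1}-v_{i+1}\ge\Delta$. After $\rho<\rho_i$ steps of stage $i$, relation (3) gives
$$c_M\equiv_rF_{i+1}-2v_i-\rho\ \ge\ \Delta+1.$$
Since $r>\Delta$, every cut has $c_M>\Delta$. Lemma 6 therefore supplies $H,x,y$ with $\delta\gamma\ne0$. After all $\rho_i$ steps, (3) and Lemma 7 supply $L,R$ that restore the invariant. This produces a point at which $\Phi$ is nonzero. ∎

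## 4. The upper bounds in Theorem 2

Given a vector space $U$, take $V=Ks\oplus U\oplus Kz$ and let $t$ be the coefficient of $z$. The cuts are the spaces $Ks\oplus W$, where $W$ is any subspace of $U$. Each of the following functions of $W$ is a capacity function.

1. $\dim BW$, for a linear map $B$ on $U$ with rows $\beta_i$. Let the block $N_{i1}$ send $u\in U$ to $\beta_i(u)z$ and kill $s$ and $z$.
2. $\dim\big((S+W)/W\big)$, for a subspace $S\subseteq U$ with basis $u_i$. Let the block $N_{1i}$ send $s$ to $u_i$ and kill $U$ and $z$.
3. $\dim\big((AW+W)/W\big)$, for $A\in\operatorname{End}U$. Use the single block $A$, extended by zero.

All unspecified blocks are zero. Rational weights are made integral by clearing denominators.

**BL.** The inequalities in (1) say that
$$\sum_jp_j\dim B_jW+\dim(U/W)\ge k$$
for all $W\subseteq U=K^k$. The left side is a nonnegative combination of functions of types 1 and 2. By Theorem 1, it makes no difference whether $W$ is rational, real or complex. The equation in (1) is checked directly.

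**QUIVER.** Put $U=\bigoplus_vU_v$, with projections $e_v$, and regard each $A_a$ as an endomorphism of $U$. The subrepresentations are exactly the subspaces invariant under all $e_v$ and all $A_a$. Let $\operatorname{pen}(W)$ be the sum of the type 3 functions of these maps. It is zero on subrepresentations and at least one elsewhere. Put
$$f(W)=\sum_{\theta_v<0}|\theta_v|\dim e_vW+\sum_{\theta_v>0}\theta_v\dim\big((U_v+W)/W\big),\qquad\tau=f(0).$$
On subrepresentations, $f(W)=\tau-\theta(W)$. So the minimizers of
$$F=f+(\tau+1)\operatorname{pen}$$
are exactly the subrepresentations maximizing $\theta$. In particular, $U$ is semistable if and only if $\theta(U)=0$ and $\min F\ge\tau$. Theorem 1 now gives part (c).

**TRI and SCALE.** The condition $\operatorname{Tr}P=\operatorname{Tr}Q$ is necessary, so assume it. Let $E_j\subseteq\mathbb C^k$ be the span of the first $j$ basis vectors. Let $\eta_i$ be the projection of $\mathbb C^l$ onto its first $i$ coordinates. With $p_{k+1}=q_{l+1}=0$, consider the condition

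$$\sum_j(p_j-p_{j+1})\dim(E_j\cap X)\le\sum_i(q_i-q_{i+1})\dim\eta_iY\quad\text{whenever }A_aX\subseteq Y\text{ for all }a.\tag{4}$$

This is Franks's $(P,Q)$-rank-nondecreasing condition for the pair $(Y^\perp,X)$, rewritten by taking orthogonal complements. We use three results from [Fr, §2.3 and §4.2].

- **(F1)** TRI holds if and only if (4) holds.
- **(F2)** SCALE holds if and only if the operators $gA_ah$ satisfy (4) for Zariski-generic $(g,h)$.
- **(F3)** If a triangular $\varepsilon$-scaling exists, then (4) holds up to an additive error $(\sqrt k+\sqrt l)\varepsilon$.

Since $\dim(E_j\cap X)=j-\dim((E_j+X)/X)$, the inequality in (4) is equivalent to
$$\sum_j(p_j-p_{j+1})\dim\big((E_j+X)/X\big)+\sum_i(q_i-q_{i+1})\dim\eta_iY\ \ge\ \operatorname{Tr}P.$$
The left side is a nonnegative combination of functions of types 1 and 2 of $W=X\oplus Y$, and it equals $\operatorname{Tr}P$ at $W=0$. The admissible pairs $(X,Y)$ are the subrepresentations of a quiver with two vertices. Adding the penalty as before turns (4) into a condition $\min F\ge\tau$.

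**Reduction to NZ.** For BL, QUIVER and TRI, rescale each network to clear its denominators and substitute it into the circuit of Proposition 8. If the coefficients are Gaussian integers, write $\Phi=\Phi_1+\sqrt{-1}\,\Phi_2$ gate by gate and output $\Phi_1^2+\Phi_2^2$.

For SCALE, use the networks of the operators $gA_ah$, with the entries of $g$ and $h$ as further variables. By Proposition 8, condition (4) holds at $(g,h)$ exactly when some coefficient of $\Phi$, as a polynomial in $\xi$, is nonzero at $(g,h)$. By (F2), SCALE therefore holds if and only if $\Phi$ is a nonzero polynomial in $(g,h,\xi)$.

**Separation and optimization.** Run Theorem 1 over $K=\mathbb Q$, or over $K=\mathbb Q(\sqrt{-1})(g,h)$ for SCALE. Store each field element as a numerator and a denominator in one growing circuit. Each arithmetic operation adds a constant number of gates, and each zero test is an NZ query.

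If the minimizer violates its inequality, Gaussian elimination in the same representation computes the dimensions occurring in that inequality. This gives a separating hyperplane whose coefficients are integers bounded by the ambient dimension. For SCALE the inequality is valid on the whole polytope: by Proposition 8 and the preceding paragraph, SCALE is equivalent to (4) for the operators $gA_ah$ over $K$.

For rational polyhedra defined by inequalities of polynomial bit length, exact separation gives exact linear optimization in oracle polynomial time [GLS]. This proves part (b).

## 5. The hardness statements in Theorem 2

We prove NZ $\le$ QUIVER $\le$ BL $\le$ TRI. The middle reduction is needed only for quivers without loops.

### 5.1 Weights that force a computation

Consider a representation on vertices $1,\dots,\ell$, without loops and with all $\dim U_v\le3$. Suppose each vertex is assigned one of two types, and define subspaces $Z_v\subseteq U_v$ in order.

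- At an *image vertex* $v$, all arrows between $v$ and earlier vertices point into $v$. Put $Z_v=\sum_{a:u\to v,\ u<v}A_aZ_u$ and $\theta_v=-4^{\ell-v}$.
- At a *preimage vertex* $v$, all such arrows point out of $v$. Put $Z_v=\bigcap_{a:v\to u,\ u<v}A_a^{-1}Z_u$ and $\theta_v=4^{\ell-v}$. An empty intersection means $U_v$.

Such a quiver is acyclic, because the latest vertex of a directed cycle would have neither type.

**Lemma 9.** Over every field, $Z$ is the unique subrepresentation maximizing $\theta$.

*Proof.* By construction, $Z$ is a subrepresentation. Let $W$ be a different one, and let $v$ be the first vertex with $W_v\ne Z_v$. Then $W_v\supsetneq Z_v$ if $v$ is an image vertex, and $W_v\subsetneq Z_v$ otherwise. So $W$ loses at least $4^{\ell-v}$ at $v$. At later vertices it gains at most $3\sum_{u>v}4^{\ell-u}=4^{\ell-v}-1$. ∎

### 5.2 From NZ to QUIVER

By [ABKM], NZ reduces to the case of circuits that compute an integer from the constant 1 using $+,-,\times$. We represent a gate of value $x$ by an image vertex with $U_v=\mathbb Q^2$ and $Z_v=\langle(1,x)\rangle$.

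- **The constant 1.** Take a preimage vertex $\mathbb Q$ with no arrows to earlier vertices. Follow it by its image under $a\mapsto(a,a)$.
- **The gates $x\pm y$.** Take a preimage vertex $\mathbb Q^3$. Map it to the vertex of $x$ by $(a,b,c)\mapsto(a,b)$ and to the vertex of $y$ by $(a,b,c)\mapsto(a,c)$. Its subspace is $\langle(1,x,y)\rangle$. Follow it by its image under $(a,b,c)\mapsto(a,b\pm c)$.
- **The gate $xy$.** Use the maps $(a,b,c)\mapsto(a,b)$ and $(a,b,c)\mapsto(b,c)$ instead. The subspace is $\langle(1,x,xy)\rangle$. Follow it by its image under $(a,b,c)\mapsto(a,c)$.

The last vertex $\ell$ is an image vertex $\mathbb Q$. It receives the *test arrow* $(a,b)\mapsto b$ from the vertex of the output gate.

Every $Z_v$ is a line, except that $Z_\ell=0$ when the output is zero. Put $\tau=\sum_v\theta_v$. Since $\theta_\ell=-1$, we have $\theta(Z)=\tau$ if the output is nonzero, and $\theta(Z)=\tau+1$ if it is zero.

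Now add vertices $\alpha$ and $\omega$ with $U_\alpha=U_\omega=\mathbb Q$. For each old vertex $v$, add arrows $\alpha\to v$ given by all coordinate inclusions, and arrows $v\to\omega$ given by all coordinate functionals. Put $\theta_\omega=-\tau$, and choose $\theta_\alpha$ so that the whole representation has weight zero.

A subrepresentation that is nonzero at $\alpha$ is the whole representation. Every other nonzero subrepresentation has the form $W\oplus U_\omega$, where $W$ is any old subrepresentation, and has weight $\theta(W)-\tau$.

By Lemma 9, the new representation is semistable if and only if the output is nonzero. If the output is zero, then $Z\oplus U_\omega$ has weight 1 and is the only subrepresentation of positive weight.

### 5.3 From QUIVER to BL

Let $U=\bigoplus_vU_v$ be a representation of a quiver without loops, with $\theta(U)=0$. Each $A_a\in\operatorname{End}U$ has square zero, so $I+A_a$ is invertible. Let $\mathcal G$ be the list consisting of $I$ and all the maps $I+A_a$. Put $\lambda=1+\max_v|\theta_v|$ and $\mu=\lambda\dim U$. For any subspace $W\subseteq U$, define

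$$f(W)=\sum_v(\lambda-\theta_v)\dim e_vW-\lambda\dim W+\mu\sum_{g\in\mathcal G}\Big[\sum_v\dim e_vgW-\dim W\Big].$$

Each bracket is nonnegative. It vanishes exactly when $gW$ is *graded*, meaning that $gW=\bigoplus_ve_vgW$.

All brackets vanish if and only if $W$ is a subrepresentation. Indeed, a subrepresentation is graded and satisfies $gW=W$ for all $g\in\mathcal G$. Conversely, suppose $W$ and $gW$ are graded, where $g=I+A_a$ and $a:u\to v$. For $w\in e_uW$, the vector $A_aw=e_vgw$ lies in $gW$. Since $g$ fixes $A_aw$, this vector lies in $W$.

Thus $f(W)=-\theta(W)$ on subrepresentations. On every other subspace, $f(W)\ge\mu-\lambda\dim U=0$. So $U$ is semistable if and only if $f\ge0$.

Put $\Lambda=\lambda+\mu|\mathcal G|$. Then
$$f(W)/\Lambda=\sum_jp_j\dim B_jW-\dim W,$$
where the $B_j$ are the surjections $e_vg:U\to U_v$. The exponent of $e_vg$ is $(\mu+\lambda-\theta_v)/\Lambda$ for the first entry $g=I$ of $\mathcal G$, and $\mu/\Lambda$ for the others. The equation in (1) holds because $f(U)=0$. So this BL instance is feasible exactly when $U$ is semistable.

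### 5.4 From BL to TRI

This step is standard. Order the exponents so that $p_1\ge p_2\ge\cdots$. Take $P=I_k$ and $Q=\bigoplus_jp_jI_{k_j}$. Let $A_j$ be $B_j$ followed by the inclusion of the $j$-th summand of $\bigoplus_j\mathbb C^{k_j}$.

For a given $X$, the smallest admissible $Y$ in (4) is $\bigoplus_jB_jX$. For this $Y$, inequality (4) reads $\dim X\le\sum_jp_j\dim B_jX$. The condition $\operatorname{Tr}P=\operatorname{Tr}Q$ is the equation in (1). By (F1), the two instances are equivalent.

This completes the proof of Theorem 2. ∎

## 6. Proof of Theorem 3

Discard all vertices with $U_v=0$. A representation of an acyclic quiver lies outside the null cone of $\prod_v\mathrm{SL}(U_v)$ if and only if it is $\theta$-semistable for some nonzero integer vector $\theta$. This follows from [Ki]; see [Ma, §2.2].

By Theorem 2(b), we can test this with an NZ oracle. Maximize each $\pm\theta_v$ over the King cone intersected with the cube $\|\theta\|_\infty\le1$.

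For the converse, take the instance $(U,\theta)$ of §5.2, and choose $b$ with all $|\theta_v|<2^b$. We add direct summands that force the weight to be proportional to $\theta$. Add vertices $u_i^+$ and $u_i^-$ for $0\le i\le b$, and extend $\theta$ by giving $u_i^\pm$ the weight $\pm2^i$.

A *star* is a representation with $\mathbb Q$ at a centre $c$ and $\mathbb Q^{m_u}$ at leaves $u$, where $\theta_c+\sum_um_u\theta_u=0$ and the leaf weights have sign opposite to $\theta_c$. Its maps lie on new arrows.

- If $\theta_c>0$, they are the coordinate inclusions $c\to u$. A subrepresentation that is nonzero at $c$ is then the whole star.
- If $\theta_c<0$, they are the coordinate functionals $u\to c$. Every nonzero subrepresentation is then nonzero at $c$.
- If $\theta_c=0$, there are no leaves.

In each case the star is $\theta$-semistable.

Let $U'$ be the direct sum of $U$ and the following stars, all extended by zero to the enlarged quiver:

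1. For each $i$: centre $u_i^+$, with leaf $u_i^-$ of multiplicity 1.
2. For each $i<b$: centre $u_{i+1}^+$, with leaf $u_i^-$ of multiplicity 2.
3. For each old vertex $v$: centre $v$, with leaves of multiplicity 1 given by the binary expansion of $|\theta_v|$.

The quiver remains acyclic, because each $u_i^+$ is a source and each $u_i^-$ is a sink.

A direct sum is $\theta'$-semistable exactly when every summand is. So if $U'$ is $\theta'$-semistable, then every star has $\theta'$-weight zero. These equations force $\theta'=\zeta\theta$ for a scalar $\zeta$. The first star with $i=0$ has a subrepresentation of $\theta'$-weight $-\zeta$, so $\zeta\ge0$.

Hence $U'$ lies outside the null cone if and only if $U$ is $\theta$-semistable. ∎

## 7. Proof of Theorem 4

Let $x=2^{2^\nu}$. Repeated squaring computes $x$ with $O(\nu)$ gates.

**(a)** Apply §5.2 and §5.3 to a circuit that computes $x$ and then outputs $x-x$. The only subspace violating (1) is $Z\oplus U_\omega$, and one of its components is $\langle(1,x)\rangle$.

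Any rational basis therefore contains a vector with two coordinates $a$ and $ax$, where $a\neq0$. Either the denominator of $a$ or the numerator of $ax$ has absolute value at least $\sqrt x=2^{2^{\nu-1}}$.

**(b)** Apply §5.2 to the circuit for $x$, but replace the test arrow by $(a,b)\mapsto a-\delta b$. For $\delta=0$ the representation is semistable. For $\delta=1/x$ it has a subrepresentation of weight 1.

Apply §5.3 and §5.4 to both representations. We obtain two TRI instances with the same $P$ and $Q$, with $k,l=\operatorname{poly}(\nu)$ and $\Lambda=2^{O(\nu)}$. The first is a yes-instance. The second violates (4) by $1/\Lambda$. They differ by $1/x$ in one entry of one Kraus operator, and in the first instance that operator has Frobenius norm $\sqrt2$.

Let $(g,h)$ be a triangular $\varepsilon$-scaling of the first instance. Put $C=\|g\|\,\|h\|$, using operator norms. Passing to the second instance changes each scaled marginal by at most
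$$2\sqrt2\,C^2/x+C^2/x^2\le4C^2/x.$$
So $(g,h)$ is an $(\varepsilon+4C^2/x)$-scaling of the second instance. By (F3),
$$1/\Lambda\le(k+l)\,(\varepsilon+4C^2/x).$$
Taking $\varepsilon=1/(2\Lambda(k+l))$ gives $C\ge\sqrt{\varepsilon x/4}=2^{2^{\nu-1}-O(\nu)}$. ∎

Lower bounds of this doubly exponential kind were previously known for tensor scaling [FR].

## 8. What remains open

For SCALE we prove the upper bound only. We do not know whether SCALE is as hard as NZ, or whether unrestricted scalings can be found in time polynomial in $\log(1/\varepsilon)$. Our algorithm also does not cover tensors with three specified marginals, such as the Kronecker polytope.
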